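\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\d{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\tF}{\widetilde F}
\newcommand{\Od}{\mathcal{O}(\delta)}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}

\begin{document}
\title[Diffusive limit for data of finite entropy]{Diffusive Limit of the Non-cutoff Vlasov--Maxwell--Boltzmann System for Large Data of Finite Entropy}
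\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the two-fluid incompressible Navier--Stokes--Fourier--Maxwell system with Ohm's law from the two-species Vlasov--Maxwell--Boltzmann system without angular cutoff, assuming of the kinetic data only the physical entropy bound. The kernel may have any exponents $\gamma>-3$, $0<s<1$ with $\gamma+2s<2$, which covers all inverse power laws. Global renormalized solutions exist, and every family of them converges for all times, along subsequences, to a dissipative solution of the fluid system. If the data converge entropically and carry no acoustic energy, the convergence is strong for as long as the fluid solution stays regular and slower than light. The main tool is a pointwise bound on the renormalized collision operator that remains valid arbitrarily far from equilibrium.
\\[2mm]
{\em Mathematics Subject Classification (2020)}: 35Q20; 35Q83; 76W05.
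\\[1mm]
{\em Keywords}: Vlasov--Maxwell--Boltzmann system; long-range interactions; renormalized solutions; hydrodynamic limit; Ohm's law.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Description of the Problem}

A dilute plasma of two species with equal masses and opposite charges is governed by the Vlasov--Maxwell--Boltzmann (VMB) system. In the diffusive scaling with Knudsen number $\e\in(0,1]$ it reads, for $x,v\in\R^3$,
\begin{equation}\label{VMB}
\left\{\begin{aligned}
&\partial_tF_\pm+\frac1\e v\cdot\nabla_xF_\pm\pm\Big(E+\frac1\e v\times B\Big)\cdot\nabla_vF_\pm=\frac1{\e^2}Q(F_\pm,F_++F_-),\\
&\partial_tE-\nabla_x\times B=-j^\e,\qquad j^\e:=\frac1{\e^2}\int v(F_+-F_-)\d v,\\
&\partial_tB+\nabla_x\times E=0,\qquad\nabla_x\cdot E=n^\e:=\frac1\e\int(F_+-F_-)\d v,\qquad\nabla_x\cdot B=0.
\end{aligned}\right.
\end{equation}
The speed of light is $1$ in these units. The collision operator is
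\[
Q(F,G)(v)=\iint_{\R^3\times\mathbb S^2}\mathcal B\,\big[F(v')G(v_*')-F(v)G(v_*)\big]\d v_*\d\sigma,
\]
where $w=v-v_*$, $v'=\frac12(v+v_*+|w|\sigma)$ and $v'_*=\frac12(v+v_*-|w|\sigma)$. Let $\vartheta\in[0,\pi]$ be the angle between $w$ and $\sigma$. We assume
\begin{equation}\label{kernel}
\begin{gathered}
\mathcal B=|w|^\gamma b(\cos\vartheta),\qquad c_b\,\vartheta^{-2-2s}\one_{\vartheta\le\pi/2}\le b\le c_b^{-1}\vartheta^{-2-2s},\\
\gamma>-3,\qquad0<s<1,\qquad\gamma+2s<2.
\end{gathered}
\end{equation}
The inverse power laws correspond to $\gamma=1-4s$, so they are all included.

As $\e\to0$ one expects the two-fluid incompressible Navier--Stokes--Fourier--Maxwell (NSFM) system with Ohm's law,
\begin{equation}\label{NSFM}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla_xu-\nu\Delta_xu+\nabla_x\varpi=\tfrac12(nE+j\times B),&&\nabla_x\cdot u=0,\\
&\partial_t\theta+u\cdot\nabla_x\theta-\kappa\Delta_x\theta=0,\\
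&\partial_tE-\nabla_x\times B=-j,&&\nabla_x\cdot E=n,\\
&\partial_tB+\nabla_x\times E=0,&&\nabla_x\cdot B=0,\\
&j=nu+\sigma_e\big(E+u\times B-\tfrac12\nabla_xn\big).
\end{aligned}\right.
\end{equation}

For small smooth perturbations of a Maxwellian this limit is well understood. Following Guo's global existence theorem \cite{GuoVMB}, it was proved for hard spheres by Jiang--Luo \cite{JL}, and with a rate by Yang--Zhong \cite{YZ}. Jiang--Lei \cite{JLei} treated soft potentials with $s\ge\frac12$. Xu--Zhou--Gong--Wu \cite{XZGW} reached $\gamma>\max\{-3,-\frac32-2s\}$ and $0<s<1$, for data that are small in a weighted Sobolev space of order six. Liu--Xu--Zhou \cite{LXZ} recently obtained a one-species counterpart.

For a neutral gas much more is known. The program of Bardos--Golse--Levermore \cite{BGL} derives the Navier--Stokes equations from DiPerna--Lions solutions \cite{DL} under the entropy bound alone. It was completed by Golse--Saint-Raymond \cite{GSR}, and extended to soft potentials by Levermore--Masmoudi \cite{LM}. Ars\'enio \cite{A} extended it to the non-cutoff solutions of Alexandre--Villani \cite{AV}.

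The corresponding program for plasmas is the subject of the monograph of Ars\'enio--Saint-Raymond \cite{AS}, in which \eqref{VMB} is the most singular regime. This is the work closest to ours. Its two-species theorems give convergence to dissipative solutions, but they are conditional. They concern a cutoff Maxwellian cross-section and assume the existence of renormalized solutions, which is not known for \eqref{VMB} with cutoff. Renormalized solutions with a defect measure do exist without cutoff \cite{AS13}, but those kernels are not covered by the limit theorems. To our knowledge, no unconditional derivation of \eqref{NSFM} from data of finite entropy has been available for any kernel. We give one for all the kernels \eqref{kernel}.

\subsection{Reformulation of the Problem}

Functions of $v$ are pairs $F=[F_+,F_-]$, and $\int\cdots\d v$ includes the sum over the two species unless these are written out. A scalar function stands for the pair with two equal components, and $q_1=[1,-1]$.

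Let $\d\lambda$ denote $\mathcal B\d\sigma\d v_*\d v$ summed over the species $(i,j)$ of the colliding particles. Under this integral $F,F_*,F',F'_*$ mean $F_i(v),F_j(v_*),F_i(v'),F_j(v_*')$. Set
\[
\jump\Phi=\Phi'+\Phi_*'-\Phi-\Phi_*,\qquad r=\sqrt{F'F'_*}-\sqrt{FF_*},\qquad D(F)=\int r^2\d\lambda.
\]
The usual entropy dissipation is at least $D(F)$. The collision term tested against $\Phi$ is
\[
\Q[\Phi]=-\frac12\int(F'F_*'-FF_*)(\Phi'-\Phi)\d\lambda=-\frac14\int(F'F_*'-FF_*)\jump\Phi\d\lambda.
\]
With $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $h(y)=y\log y-y+1$, put
\[
H(F)=\int\mu\,h(F/\mu)\d v,\qquad\HH(t)=\int_{\R^3}\Big\{\frac{H(F)}{\e^2}+\frac{|E|^2+|B|^2}2\Big\}\d x.
\]

We truncate $F$ at the Gaussian level $\omega=e^{-|v|^2/3}$. A \emph{renormalization} is a smooth concave function $\beta$ on $[0,\infty)$ with $\beta(y)=y$ for $y\le1$ and $\beta$ constant for large $y$. We write
\[
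G=F/\omega,\qquad\tF=\omega\beta(G),\qquad p=\frac{\mathrm d\beta}{\mathrm dy}(G),\qquad\zeta=\beta(G)-Gp.
\]
Thus $0\le p\le1$, and $p\ne0$ forces $F\le C\omega$. Also $0\le\zeta\le C$, and $p=1$, $\zeta=0$ where $F\le\omega$.

\begin{definition}\label{def1}
Let $(F_0,E_0,B_0)$ satisfy $F_0\ge0$, $\HH(0)<\infty$ and the two divergence constraints. A triple $(F,E,B)$ with $F\ge0$ is a \emph{renormalized solution} of \eqref{VMB} if the following hold. Equations are understood in distributions on $[0,\infty)\times\R^3$, with these initial data.

(a) There is a function $\mathfrak m\ge0$ such that for a.e.\ $t$,
\begin{equation}\label{entropy}
\HH(t)+\mathfrak m(t)+\frac1{\e^4}\int_0^t\!\!\int D(F)\d x\d\tau\le\HH(0).
\end{equation}

(b) Maxwell's equations and the continuity equation of each species hold. Moreover, with $\mathbb T=E\otimes E+B\otimes B-\frac12(|E|^2+|B|^2)\mathbb I$,
\begin{equation}\label{mom}
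\partial_t\Big(\frac1\e\int vF\d v+E\times B+\mathfrak m_0\Big)+\nabla_x\cdot\Big(\frac1{\e^2}\int v\otimes v\,(F-\mu)\d v-\mathbb T+\mathfrak m_1\Big)=0.
\end{equation}
Here $\mathfrak m_0(t),\mathfrak m_1(t)$ are measures in $x$ whose total variations are at most $\mathfrak m(t)$ and $C\mathfrak m(t)$, respectively.

(c) For each renormalization there is a measure $\Xi\ge0$ in $(t,x,v)$, of total mass at most $C_\beta\e^2\HH(0)$, such that for all $\varphi\in C_c^\infty(\R^3_v)$,
\begin{multline}\label{ren}
\partial_t\!\int\!\tF\varphi\d v+\frac1\e\nabla_x\cdot\!\int\! v\tF\varphi\d v-\!\int\! q_1\Big\{\tF\Big(E+\frac1\e v\times B\Big)\cdot\nabla_v\varphi+\zeta\varphi\,E\cdot\nabla_v\omega\Big\}\d v\\
=\frac1{\e^2}\Q[p\varphi]+\int\varphi\,\Xi(\mathrm dv).
\end{multline}
The constants $C$, $C_\beta$ do not depend on $\e$ or on the data.
\end{definition}

Lemma \ref{lemQ} shows that $\Q[p\varphi]$ converges absolutely. The measure $\Xi$ comes from \cite{AV}, its control by the entropy dissipation from \cite{A,AS13}, and the momentum defects from \cite{LiM,AS}. Smooth solutions with enough decay satisfy the definition with all defects equal to zero.

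\subsection{Notations}

We write $\langle f,g\rangle=\int fg\,\mu\d v$, $|g|^2=\langle g,g\rangle$ and $\vv=(1+|v|^2)^{1/2}$. The norm $\|\cdot\|$ is that of $L^2_x$, and $\mathcal P$ is the Leray projection. Let
\[
\N=\mathrm{span}\{1,q_1,v,|v|^2\},\qquad\psi=\tfrac12(|v|^2-5),\qquad A=v\otimes v-\tfrac13|v|^2\mathbb I.
\]
The orthogonal projection onto $\N$ is $\PP$, and $\PP^\perp=\mathbf I-\PP$. With $\gamma_0=\min\{\gamma,-1\}$, set
\[
\D(z,z_1)=\frac14\int\mu\mu_*\jump z\jump{z_1}\d\lambda,\qquad\D(z)=\D(z,z),\qquad|z|_-^2=\int\vv^{\gamma_0}z^2\mu\d v.
\]
Let $\mathcal W$ be the Hilbert space with squared norm $|z|_-^2+\D(z)$. By Lemma \ref{lemlin} below, each polynomial $S\perp\N$ determines a unique $\widehat S\in\mathcal W\cap\N^\perp$ with
\begin{equation}\label{hat}
\D(\widehat S,z)=\langle S,z\rangle\qquad\text{for all }z\in\mathcal W.
\end{equation}
Summing over components, the transport coefficients are
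\[
\nu=\tfrac1{20}\langle A,\widehat A\rangle,\qquad\kappa=\tfrac1{15}\langle v\psi,\widehat{v\psi}\rangle,\qquad\sigma_e=\tfrac13\langle q_1v,\widehat{q_1v}\rangle.
\]
For $U=(u,\theta,n,E,B)$ and for fluxes $\Sigma=(\Pi,\mathsf h,J)$ we use the Euclidean structures
\[
|U|^2=2|u|^2+5\theta^2+\tfrac12n^2+|E|^2+|B|^2,\qquad|\Sigma|^2=\frac{|\Pi|^2}{4\nu}+\frac{|\mathsf h|^2}{5\kappa}+\frac{|J|^2}{\sigma_e}.
\]
Finally, the fluctuation of a solution $F^\e$ is
\[
g^\e=\frac2\e\Big(\sqrt{F^\e/\mu}-1\Big),\qquad\text{so that}\qquad F^\e=\mu\Big(1+\frac\e2g^\e\Big)^2.
\]

\subsection{Main Results}

The existence of Leray solutions is open for systems of the type \eqref{NSFM}; see \cite{AS,HIS}. As in \cite{AS}, the global limit is therefore a dissipative solution. We use the formulation in which all defects are dominated by the defect of energy, in the spirit of \cite{BDS,FGSW}.

\begin{definition}\label{def2}
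A function $U\in L^\infty(\R^+;L^2_x)$ is a \emph{dissipative solution} of \eqref{NSFM} with data $U_0$ and initial defect $\mathfrak d_0\ge0$ if there are $\Sigma\in L^2_{t,x}$, a function $\mathfrak d\ge0$ and a nondecreasing function $\mathfrak b\ge0$ such that
\begin{equation}\label{energy}
\tfrac12\|U(t)\|^2+\mathfrak d(t)+\mathfrak b(t)+\int_0^t\|\Sigma\|^2\d\tau\le\tfrac12\|U_0\|^2+\mathfrak d_0\qquad\text{for a.e. }t,
\end{equation}
and such that $\nabla_x\cdot u=\nabla_x\cdot B=0$, $\nabla_x\cdot E=n$ and
\begin{equation}\label{diss}
\left\{\begin{aligned}
&\partial_t(2u+E\times B+\mathfrak p)+\nabla_x\cdot(2u\otimes u+\Pi-\mathbb T+\mathfrak r)=0,\\
&5\partial_t\theta+\nabla_x\cdot(5\theta u+\mathsf h+\mathfrak r)=\mathfrak r+\mathfrak s,\\
&\partial_tE-\nabla_x\times B=-j,\qquad\partial_tB+\nabla_x\times E=0,\qquad j=nu+J+\mathfrak r,\\
&\Pi=-2\nu(\nabla_xu+\nabla_xu^{T})+\mathfrak r,\qquad\mathsf h=-5\kappa\nabla_x\theta+\mathfrak r,\\
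&J=\sigma_e\big(E+u\times B-\tfrac12\nabla_xn\big)+\mathfrak r.
\end{aligned}\right.
\end{equation}
The first equation is tested against solenoidal fields, with initial value $2u_0+E_0\times B_0+\mathfrak p_0$. Each $\mathfrak r$ stands for its own time-dependent measure in $x$. In total variation,
\[
\|\mathfrak r(t)\|_{\mathcal M}\le C\mathfrak d(t),\qquad\|\mathfrak p(t)\|_{\mathcal M}\le\mathfrak d(t),\qquad\|\mathfrak p_0\|_{\mathcal M}\le\mathfrak d_0.
\]
The distribution $\mathfrak s$ satisfies, for test functions $\chi$ vanishing after time $t$,
\begin{equation}\label{sbound}
|\mathfrak s(\chi)|^2\le C\,\mathfrak b(t)\int_0^t\|\chi(\tau)\|_{L^\infty_x}^2\,\mathfrak d(\tau)\d\tau.
\end{equation}
\end{definition}

When $\mathfrak d=0$, \eqref{diss} is \eqref{NSFM} in conservative form.

Our first statement ensures that the limit theorems are unconditional. Existence of solutions with a defect measure is due to \cite{AS13}. We include a proof because we need precisely the properties (a)--(c).

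\begin{theorem}\label{thm1}
Assume \eqref{kernel}. For every $\e\in(0,1]$ and all data as in Definition \ref{def1}, the system \eqref{VMB} has a global renormalized solution.
\end{theorem}

The next two theorems are the main results.

\begin{theorem}\label{thm2}
Assume \eqref{kernel}. Let $(F^\e,E^\e,B^\e)$ be any renormalized solutions with $\sup_\e\HH^\e(0)<\infty$. Every sequence $\e\to0$ has a subsequence along which $\HH^\e(0)\to\HH_0$, the data $(g^\e_0,E_0^\e,B_0^\e)$ converge weakly in $L^2$ to some $(g_0,E_0,B_0)$, and
\[
(g^\e,E^\e,B^\e)\to\big(\tfrac12nq_1+u\cdot v+\theta\psi,\ E,\ B\big)\qquad\text{weakly-$*$ in }L^\infty(\R^+;L^2).
\]
The limit $U=(u,\theta,n,E,B)$ is a global dissipative solution of \eqref{NSFM} with
\begin{equation}\label{data}
\begin{gathered}
U_0=\big(\tfrac12\mathcal P\langle v,g_0\rangle,\ \tfrac15\langle\psi,g_0\rangle,\ \langle q_1,g_0\rangle,\ E_0,\ B_0\big),\\
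\mathfrak d_0=\HH_0-\tfrac12\|\PP^\perp g_0\|^2-\tfrac12\|U_0\|^2,
\end{gathered}
\end{equation}
and $j^\e\to j$ in distributions.
\end{theorem}

\begin{theorem}\label{thm3}
In the setting of Theorem \ref{thm2}, suppose that the whole family of data converges weakly to $(g_0,E_0,B_0)$, and that
\begin{equation}\label{prep}
\HH^\e(0)\to\tfrac12\big(\|g_0\|^2+\|E_0\|^2+\|B_0\|^2\big),\qquad\nabla_x\cdot\langle v,g_0\rangle=0,\qquad\langle|v|^2,g_0\rangle=0.
\end{equation}
Let $\bar U\in C([0,T);H^4_x)$, $T\le\infty$, solve \eqref{NSFM} with data $U_0$, and assume $\|\bar u(t)\|_{L^\infty_x}<1$ for $t<T$. Then for all $0<t_0<t_1<T$,
\[
\lim_{\e\to0}\ \operatorname*{ess\,sup}_{t_0\le t\le t_1}\Big\{\big\|g^\e-\big(\tfrac12\bar nq_1+\bar u\cdot v+\bar\theta\psi\big)\big\|+\|E^\e-\bar E\|+\|B^\e-\bar B\|\Big\}=0,
\]
and $j^\e\to\bar j$ in distributions on $(0,T)\times\R^3$. If $\PP^\perp g_0=0$, one may take $t_0=0$.
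\end{theorem}

\begin{remark}
No smallness is imposed on $\bar\theta,\bar n,\bar E,\bar B$ or on the derivatives of $\bar u$. The kinetic data need no regularity, may vanish on open sets, may be unbounded, and may have an arbitrary microscopic part $\PP^\perp g_0$. Every $U_0\in H^4_x$ satisfying the constraints is attained: take Maxwellians with densities $1-\e\theta_0\pm\e n_0/2$, velocity $\e u_0$ and temperature $1+\e\theta_0$. For small smooth $U_0$ one has $T=\infty$ by \cite{JL18}.
\end{remark}

\begin{remark}
We do not prove that the defects vanish after the fluid solution loses regularity, and we obtain no rate. The condition $|\bar u|<1$ makes the field energy modulated by $\bar u$ positive; a restriction of this kind also occurs in \cite{AS}. Acoustic waves are allowed in Theorem \ref{thm2}, where their energy is part of $\mathfrak d_0$, but not in Theorem \ref{thm3}.
\end{remark}

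\begin{remark}
Outside Section \ref{secexist}, the only lower bound we use is $b\ge c>0$ for $\vartheta\le\pi/2$. Theorems \ref{thm2} and \ref{thm3} therefore also hold for cutoff kernels, including hard spheres, whenever solutions exist.
\end{remark}

\subsection{Difficulties and Innovations}

\subsubsection{Absence of compactness}
The proofs in \cite{GSR,LM,A} rest on the equi-integrability of $|g^\e|^2$, which is obtained from the transport equation. In \eqref{VMB} the magnetic force acts at the same order as the transport, and $B^\e$ is only bounded in $L^2$. We use no compactness at all in the limit $\e\to0$. Instead we bound every error, pointwise in $(t,x)$, by a single density $\delta^\e$ whose integral converges to the energy defect. The relative energy argument, which goes back in this context to \cite{SR,AS}, is then run at the fluid level.

\subsubsection{The collision term far from equilibrium}
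Concentrations of $|g^\e|^2$ are not excluded, so points where $F^\e$ is far from $\mu$ contribute to the heat equation at leading order. Lemma \ref{lemQ} bounds the energy conservation defect there by $(D\int\vv^2F)^{1/2}$, up to a negligible term. It matters that the mass enters linearly under the square root, and that no factor $|\log\e|$ multiplies it. The proof is a self-improving form of the arguments of \cite{ADVW,AV}.

\subsubsection{Relaxation without a spectral gap}
Near equilibrium we project $\sqrt F$ onto the square roots of Maxwellians. The remainder is then controlled by $D(F)$ alone (Lemma \ref{lemrelax}). A commutation with the Ornstein--Uhlenbeck semigroup (Lemma \ref{lemdense}) removes any need for pointwise estimates on $\widehat S$.

\subsubsection{Local conservation of momentum}
The current is only integrable. If the fields are mollified in the usual way, the local momentum balance is therefore lost. We use a local higher-order regularization of Maxwell's equations, in the style of Bopp--Podolsky electrodynamics.

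\medskip
Section \ref{secnon} contains estimates in $v$ at a fixed point $(t,x)$. Section \ref{secapriori} draws their consequences for a family of solutions. Theorem \ref{thm1} is proved in Section \ref{secexist}, and Theorems \ref{thm2} and \ref{thm3} in Section \ref{seclimit}.

\section{Nonlinear Estimates}\label{secnon}

Throughout this section $F\ge0$ is a function of $v$ with $H=H(F)$ and $D=D(F)$ finite. Fix $s_1\in(s,1)$ with $\ell:=\max\{0,\gamma+2s_1\}<2$, and let
\[
\varrho=\int\vv^2F\d v,\qquad\varrho_\sharp=\int\vv^\ell F\one_{F\ge\omega}\d v.
\]

\subsection{Preliminary Lemmas}

Since $h(y)\ge(\sqrt y-1)^2$ and $\log(\omega/\mu)-1\ge\vv^2/6$, we have
\begin{equation}\label{el1}
\int(\sqrt F-\sqrt\mu)^2\d v\le H,\qquad\vv^2F\one_{F\ge\omega}\le6\mu h(F/\mu),\qquad\varrho\le C+6H.
\end{equation}
If $0\le M\le\omega/4$, and in particular if $M=\mu$, then
\begin{equation}\label{el2}
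|\tF-M|+\omega\zeta\le C\sqrt\omega\,|\sqrt F-\sqrt M|,\qquad0\le F-\tF\le F\one_{F\ge\omega}\le4(\sqrt F-\sqrt M)^2.
\end{equation}

Let $\d\lambda_0$ be defined like $\d\lambda$, with the cutoff kernel $|w|^{\gamma_0}\one_{\vartheta\le\pi/2}$. The set
\[
\Omega=\{|w|\ge K^{-1}(1+|v+v_*|)\}
\]
is invariant under collisions. On it $\d\lambda_0\le C_K\d\lambda$ and $|w|^{\gamma_0}\le C_K\vv^{\gamma_0}$.

\begin{lemma}\label{lemlin}
Let $K$ be large and $M=\mu e^\phi$ with $\phi\in\N$ small. If $\vv^{\gamma_0/2}Y\in L^2$ and $Y$ is orthogonal to $\sqrt M\N$ in $L^2(\mathrm dv)$, then
\[
\int\vv^{\gamma_0}Y^2\d v\le C\int_\Omega MM_*\jump{Y/\sqrt M}^2\d\lambda_0.
\]
In particular, $|z|_-^2\le C\D(z)$ on $\mathcal W\cap\N^\perp$.
\end{lemma}

\begin{proof}
For one species and $-3<\gamma_0<0$, Guo \cite{Guo} proved that $\int\mu\mu_*\jump y^2\d\lambda_0$ controls the squared distance, in $L^2(\vv^{\gamma_0}\mu)$, from $y$ to $\mathrm{span}\{1,v,|v|^2\}$. For a pair, the terms $i=j$ thus control the distance to the ten-dimensional space of pairs of such polynomials. On that space the terms $i\ne j$ vanish only if $y_+-y_-$ is constant, that is, only on $\N$. As the form is bounded by $C|y|_-^2$, it controls the distance to $\N$.

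A translation and a dilation in $v$ give the same statement for $M$, uniformly in $\phi$. The projection onto $\N$ is bounded in the weighted norm. This proves the inequality without the restriction to $\Omega$.

Outside $\Omega$ we have $|w|\le C\vv/K$, so $\int_{\Omega^c}|w|^{\gamma_0}M_*\d v_*\le CK^{-3-\gamma_0}\vv^{\gamma_0}$. The contribution of $\Omega^c$ is therefore absorbed when $K$ is large.
\end{proof}

\begin{lemma}\label{lemrelax}
There is $\eta_0\in(0,1)$ with the following property. If $H\le\eta_0^2$, there is $\phi\in\N$, depending continuously on $\sqrt F\in L^2$, such that $M=\mu e^\phi\le\omega/4$ and $Y=\sqrt F-\sqrt M$ satisfy
\[
\big|\phi-2\PP(\sqrt{F/\mu}-1)\big|\le CH,\qquad|\phi|\le CH^{1/2},\qquad\int\vv^{\gamma_0}Y^2\d v\le CD.
\]
\end{lemma}

\begin{proof}
Apply the implicit function theorem near $(\phi,\sqrt F)=(0,\sqrt\mu)\in\N\times L^2$ to the equations $\int(\sqrt F-\sqrt M)\sqrt M\,\chi\d v=0$, $\chi\in\N$. With \eqref{el1} this gives $\phi$, the first two bounds and $\int Y^2\d v\le C\eta_0^2$. Since $M'M_*'=MM_*$,
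\begin{equation}\label{rexp}
r=\sqrt{MM_*}\,\jump{Y/\sqrt M}+Y'Y_*'-YY_*.
\end{equation}
Lemma \ref{lemlin} now yields
\[
\int\vv^{\gamma_0}Y^2\d v\le CD+C\int_\Omega Y^2Y_*^2\d\lambda_0\le CD+C\eta_0^2\int\vv^{\gamma_0}Y^2\d v.
\]
The last term is absorbed for small $\eta_0$.
\end{proof}

From now on $\chi_R(v)=\chi_1(v/R)$, where $0\le\chi_1\le1$ is smooth and radial, equals $1$ for $|v|\le1$, and vanishes for $|v|\ge2$.

\begin{lemma}\label{lemdense}
The space $C_c^\infty$ is dense in $\mathcal W$ and in $\mathcal W\cap L^2(\mu)$. For every polynomial $S\perp\N$ there are $\varphi_k\in C_c^\infty$ with $\varphi_k\to\widehat S$ in $\mathcal W$ and $\sup_k\int\omega|v\times\nabla\varphi_k|\d v<\infty$.
\end{lemma}

\begin{proof}
Let $T_t=e^{t(\Delta-v\cdot\nabla)}$ on $\R^d$. Conjugation by the square root of the Gaussian turns $T_t$ into the Hermite semigroup, whose kernel is at most $e^{dt/2}$ times the heat kernel. By Muckenhoupt's maximal theorem, $T_t$ is bounded for $t\le1$, and strongly continuous, on the Gaussian $L^2$ space with any additional $A_2$ weight. We use the weights $1$ and $\vv^{\gamma_0}$ on $\R^3$, and $|v-v_*|^\gamma$ on $\R^6$.

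Put $Z=z_i(v)+z_j(v_*)$. Let $\pi_l$ project onto spherical harmonics of degree $l$ in $w/|w|$, with $v+v_*$ and $|w|$ fixed. The Funk--Hecke formula gives
\[
\D(z)=\sum_{i,j}\sum_{l\ge1}\lambda_l\iint|w|^\gamma\mu\mu_*|\pi_lZ|^2\d v\d v_*,\qquad\lambda_l=\frac12\int b\,\big(1-P_l(\cos\vartheta)\big)\d\sigma,
\]
where $P_l$ is the Legendre polynomial. The semigroup on $\R^6$ commutes with rotations of $w$, hence with $\pi_l$, and it maps $Z$ to $T_tz_i+T_tz_j$. Dominated convergence in $l$ gives $\D(T_tz-z)\to0$ as $t\to0$.

Since $\lambda_l\le Cl(l+1)$, the same formula gives $\D(z)\le C\int\vv^4|\nabla z|^2\mu\d v$. For $t>0$ the function $\sqrt\mu\,T_tz$ is in the Schwartz class. Hence $\chi_RT_tz\to T_tz$ in both spaces as $R\to\infty$, which proves density.

Choose $\varphi_k=\chi_{R_k}T_{t_k}\widehat S$. The map $S\mapsto\varphi_k$ commutes with rotations, so $v\times\nabla\varphi_k$ is the image of $v\times\nabla S$. It is thus bounded in $|\cdot|_-$, and hence in $L^1(\omega)$.
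\end{proof}

\subsection{Estimates on the Renormalized Collision Term}

In the next two lemmas the kernel may be replaced by
\[
\min\{|w|^\gamma,N\}\,b\,\one_{\vartheta_1\le\vartheta\le\vartheta_0},\qquad1\le N\le\infty,\quad0\le\vartheta_1<\vartheta_0\le\pi,
\]
with $\lambda,D,\Q$ changed accordingly. Constants do not depend on $N,\vartheta_0,\vartheta_1$. Let
\[
\mathsf k(w)=|w|^\gamma\int_{\vartheta\le\vartheta_0}b\,\min\{1,\langle w\rangle^2\vartheta^2\}\d\sigma.
\]
With $a=2(s_1-s)$ we have $\mathsf k\le C\vartheta_0^a|w|^\gamma\langle w\rangle^{2s_1}$, and therefore
\begin{equation}\label{kint}
\int\mathsf k(v-v_*)\sqrt{\omega(v)}\d v\le C\vartheta_0^a\langle v_*\rangle^\ell.
\end{equation}
Call a collision \emph{near} if $|v'-v|\le1$ and $\vartheta\le\pi/2$, and \emph{far} otherwise. Both classes are invariant under the collision symmetries, and
\begin{equation}\label{kbound}
\int\mathcal B\,\big(\min\{1,|v'-v|^2\}+\one_{\rm far}\big)\d\sigma\le C\mathsf k(w).
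\end{equation}

Put $m=\min\{\sqrt{FF_*},\sqrt{F'F'_*}\}$. Then $|F'F_*'-FF_*|=|r|(2m+|r|)$, so
\begin{equation}\label{CS}
|\Q[\Phi]|\le\|\Phi\|_\infty D+\int|r|\,m\,|\Phi'-\Phi|\d\lambda.
\end{equation}
If the right side is finite, the same bound holds with $\frac12|\jump\Phi|$ in place of $|\Phi'-\Phi|$.

We shall repeatedly use one reduction. In an integrand that is symmetric under the exchange of primed and unprimed variables, we may assume $G\le G'$. If the integrand vanishes when $p=p'=0$, then on its support $F\le C\omega$, and so
\begin{equation}\label{red}
m^2\le CF_*\omega.
\end{equation}

For $R\ge1$ let $W_R=\vv^4/(1+R^{-4}\vv^4)$. Then $W_R\le R^4$ and $|\nabla W_R|+|\nabla^2W_R|\le CW_R$. Define
\[
I_W=\int_{\rm near}F_*\,\omega W\,(p'-p)^2\d\lambda.
\]

\begin{lemma}\label{lemI}
We have
\[
I_1\le CD+C\iint F_*\,\mathsf k\,e^{|v|}\omega\one_{F\ge\omega}\d v\d v_*,\qquad I_{W_R}\le CR^4D+C\varrho.
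\]
\end{lemma}

\begin{proof}
By monotone convergence we may assume $\vartheta_1>0$. All the integrals below then converge, because $F'F_*'\le2FF_*+2r^2$. Let $W\ge0$ be bounded in $C^2$. By concavity,
\[
\Gamma:=\beta(G')+p'(G-G')-\beta(G)\ge c\,(p'-p)^2.
\]
A direct computation gives
\[
F(p'W'-pW)=\omega W'\Gamma+\tF(W'-W)-\omega(\zeta'W'-\zeta W).
\]
Multiply by $F_*$ and integrate over near collisions:
\begin{equation}\label{ident}
\Q_{\rm near}[pW]=\int_{\rm near}F_*\omega W'\Gamma\d\lambda+X_1-X_2,
\end{equation}
where
\[
X_1=\int_{\rm near}F_*\tF(W'-W)\d\lambda,\qquad X_2=\int_{\rm near}F_*\omega(\zeta'W'-\zeta W)\d\lambda.
\]
The azimuthal mean of $v'-v$ is $-w\sin^2(\vartheta/2)$. Taylor's formula therefore gives
\begin{equation}\label{X1}
|X_1|\le C\iint F_*\,\mathsf k\,\omega\sup_{|y|\le1}\big(|\nabla W|+|\nabla^2W|\big)(v+y)\d v\d v_*.
\end{equation}

For $X_2$ we use the change of variables of the cancellation lemma \cite{ADVW}. Fix $v_*$ and $\vartheta$, and put $c_\vartheta=\cos(\vartheta/2)$, $t_\vartheta=\tan(\vartheta/2)$ and $w'=v'-v_*$. Then $|w'|=c_\vartheta|w|$ and $v=v'+|w'|t_\vartheta e$ with a unit vector $e\perp w'$. Passing from $v$ and the azimuth to $(v',e)$ produces the Jacobian $c_\vartheta^{-3}$. With $\Psi(y)=\min\{y^\gamma,N\}$ we obtain $X_2=\iint F_*\zeta W\,\mathsf T\d v\d v_*$, where
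\begin{multline*}
\mathsf T=\int_{\vartheta_1}^{\min\{\vartheta_0,\pi/2\}}\!\!b\sin\vartheta\int_{e\perp w}\Big\{c_\vartheta^{-3}\Psi\Big(\frac{|w|}{c_\vartheta}\Big)\one_{|w|t_\vartheta\le1}\,\omega(v+|w|t_\vartheta e)\\
-\Psi(|w|)\one_{|w|c_\vartheta t_\vartheta\le1}\,\omega(v)\Big\}\d e\d\vartheta.
\end{multline*}
The two indicators differ only where $\langle w\rangle\vartheta\ge c$. Moreover $|c_\vartheta^{-3}\Psi(|w|/c_\vartheta)-\Psi(|w|)|\le C\vartheta^2|w|^\gamma$, the vector $e$ has mean zero, and $|\nabla^2\omega(v+y)|\le Ce^{|v|}\omega(v)$ for $|y|\le1$. Hence $|\mathsf T|\le C\mathsf k\,e^{|v|}\omega$, and
\begin{equation}\label{X2}
|X_2|\le C\iint F_*\,\mathsf k\,e^{|v|}\omega W\one_{F\ge\omega}\d v\d v_*.
\end{equation}

Now take $W=1$ or $W=W_R$, so that $W'\approx W$ on near collisions. By \eqref{CS} and \eqref{red},
\[
|\Q_{\rm near}[pW]|\le\|W\|_\infty D+C(\|W\|_\infty D)^{1/2}\Big(I_W+\int_{\rm near}F_*\omega\frac{(W'-W)^2}W\d\lambda\Big)^{1/2}.
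\]
The first term on the right of \eqref{ident} is at least $cI_W$, so $I_W$ can be absorbed. For $W=1$, both $X_1$ and the last integral vanish. For $W=W_R$, they and $X_2$ are bounded by $C\varrho$, by \eqref{kint} and \eqref{kbound}.
\end{proof}

Let $\psi_R=\chi_R\psi$.

\begin{lemma}\label{lemQ}
For $\varphi\in C_c^\infty$ the integral $\Q[p\varphi]$ converges absolutely, and
\begin{align}
|\Q[p\varphi]|&\le C\|\varphi\|_\infty D+C\|\varphi\|_{C^1}(\vartheta_0^aD\varrho)^{1/2},\label{Q1}\\
\Q[p\varphi]&\ge-C\|\varphi\|_{C^2}\vartheta_0^a\varrho\qquad\text{if }\varphi\ge0.\label{Q2}
\end{align}
Moreover, uniformly in $R\ge1$,
\begin{align}
|\Q[p\psi_R]|&\le CR^2D+C(D\varrho)^{1/2},\label{Q3}\\
|\Q[p\psi_R]|&\le CR^2D+CD^{1/2}\big(e^{2R}\varrho_\sharp+e^{-R^2/8}\big)^{1/2}.\label{Q4}
\end{align}
\end{lemma}

\begin{proof}
On far collisions we use $m^2(p\varphi)^2\le CF_*\omega\varphi^2$ and symmetry. On near collisions we use \eqref{red} and $|p'\varphi'-p\varphi|\le|\varphi||p'-p|+|\varphi'-\varphi|$. With \eqref{kint} and \eqref{kbound} this gives
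\[
\int m^2(p'\varphi'-p\varphi)^2\d\lambda\le C\|\varphi\|_\infty^2I_1+C\|\varphi\|_{C^1}^2\vartheta_0^a\varrho.
\]
Since $\psi_R^2+|\nabla\psi_R|^2\le CW_R$, the same integral for $\varphi=\psi_R$ is at most $CI_{W_R}+C\varrho$. Now \eqref{CS} and Lemma \ref{lemI} give absolute convergence, \eqref{Q1} and \eqref{Q3}.

For \eqref{Q2} we may assume $\vartheta_1>0$. The near part is bounded below by \eqref{ident}--\eqref{X2} with $W=\varphi$. The far part is $\int_{\rm far}(F'F_*'-FF_*)p\varphi\d\lambda$, whose integrand is at least $-CF_*\omega\varphi$.

For \eqref{Q4}, write $\psi$ for $\psi_R$ in the identity
\begin{multline*}
\jump{p\psi}=(p'-p)\psi'+(p'_*-p_*)\psi'_*+pp_*\jump\psi\\
+p(1-p_*)(\psi'-\psi)+p_*(1-p)(\psi'_*-\psi_*).
\end{multline*}
We estimate each term in $L^2(m^2\d\lambda)$.

The third term vanishes for $|v|^2+|v_*|^2\le R^2$, and $m^2p^2p_*^2\le C\omega\omega_*$. Its square integral is thus at most $CR^4e^{-R^2/6}$.

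For the fourth, $m^2p^2(1-p_*)^2\le C\omega F_*\one_{F_*\ge\omega_*}$, which gives $CR^4\varrho_\sharp$. The fifth is symmetric to it.

The first two terms give $CR^4\int m^2(p'-p)^2\d\lambda$. Assume $G\le G'$, so that $F\le C\omega$ and $F'\ge\omega'$ on the support. On far collisions, either $F_*\ge\omega_*$ and $m^2\le C\omega F_*\one_{F_*\ge\omega_*}$, or else
\[
m^2\le C\omega\omega_*=C\omega'\omega'_*\le C\omega'_*F'\one_{F'\ge\omega'}.
\]
Both cases contribute at most $C\varrho_\sharp$. Near collisions contribute at most $CI_1$. Insert $F_*\le\omega_*+F_*\one_{F_*\ge\omega_*}$ in Lemma \ref{lemI} and split at $|v|=R$:
\[
I_1\le CD+C\varrho_\sharp+C\int\vv^\ell e^{|v|}\omega\one_{F\ge\omega}\d v\le CD+Ce^R\varrho_\sharp+Ce^{-R^2/4}.
\]
The second form of \eqref{CS} now gives \eqref{Q4}.
\end{proof}

For the non-grazing part of the kernel we shall use
\begin{equation}\label{nongraz}
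\Q_{\vartheta>\vartheta_0}[p\varphi]=\int_{\vartheta>\vartheta_0}\big(r^2+2r\sqrt{FF_*}\big)p\varphi\d\lambda.
\end{equation}

\begin{lemma}\label{lemlim}
Let $F_k(t,x,v)$ satisfy $H(F_k)\to0$ in $L^1_{\rm loc}(\mathrm dt\mathrm dx)$. Let $a_k\to0$, and suppose that $r_k/a_k\rightharpoonup\frac12\sqrt{\mu\mu_*}\jump z$ in $L^2(\mathrm dt\mathrm dx\mathrm d\lambda)$. Then for $\varphi\in C_c^\infty$ we have $a_k^{-1}\Q[p_k\varphi]\to-\D(z,\varphi)$ when tested against bounded, compactly supported functions of $(t,x)$.
\end{lemma}

\begin{proof}
By \eqref{Q1}, the angles $\vartheta\le\vartheta_0$ contribute $O(a_k+\vartheta_0^{a/2})$. In \eqref{nongraz} the term $r_k^2$ contributes $O(a_k)$.

The function $\sqrt{F_k}\,p_k\le C\sqrt\omega$ tends to $\sqrt\mu$ in measure. By \eqref{el1}, $\int\vv^2(\sqrt{F_k}-\sqrt\mu)^2\d v\to0$ in $L^1_{\rm loc}$. So $\sqrt{F_kF_{k*}}\,p_k\varphi\to\sqrt{\mu\mu_*}\,\varphi$ strongly in $L^2(\one_{\vartheta>\vartheta_0}\mathrm d\lambda)$, locally in $(t,x)$. The limit of the non-grazing part is therefore
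\[
\int_{\vartheta>\vartheta_0}\mu\mu_*\jump z\varphi\d\lambda=-\frac14\int_{\vartheta>\vartheta_0}\mu\mu_*\jump z\jump\varphi\d\lambda.
\]
Let $\vartheta_0\to0$.
\end{proof}

\section{The a Priori Estimates}\label{secapriori}

Consider a family as in Theorem \ref{thm2} and fix one renormalization. We pass to subsequences without further mention, and drop the index $\e$ from $F,H,D$. By \eqref{entropy} and \eqref{el1},
\[
\int H\d x\le C\e^2,\qquad\iint D\d x\d t\le C\e^4,
\]
and $(g^\e,E^\e,B^\e)$ has a weak-$*$ limit $(g,E,B)$ in $L^\infty_tL^2$. We choose
\[
R=|\log\e|^{3/4},\qquad\text{so that}\qquad e^R=\e^{-o(1)},\quad e^{-R^2/8}=O(\e^k)\ \text{ for all }k.
\]

\subsection{The Energy Defect}

Let $g^\flat=g^\e\one_{|g^\e|\le\e^{-1/2}}$, where the modulus is taken pointwise in $v$. Then $g^\e-g^\flat\to0$ in $L^\infty_tL^1(\mu\d v\d x)$, so $g^\flat$ also converges weakly to $g$. Define
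\[
\delta^\e(t,x)=\frac12|g^\flat-g|^2+\frac1{\e^2}\int_{|g^\e|>\e^{-1/2}}\mu\,h(F/\mu)\d v+\frac12|E^\e-E|^2+\frac12|B^\e-B|^2.
\]
Let $\mathfrak d(t)$ be the weak-$*$ limit in $L^\infty(\R^+)$ of $\int\delta^\e\d x+\mathfrak m^\e$. Where $|g^\e|\le\e^{-1/2}$ we have $\e^{-2}h(F/\mu)=\frac12(g^\e)^2(1+O(\e^{1/2}))$. Hence
\begin{equation}\label{Hlim}
\HH^\e+\mathfrak m^\e\to\tfrac12\big(\|g\|^2+\|E\|^2+\|B\|^2\big)+\mathfrak d\qquad\text{weakly-$*$ in }L^\infty(\R^+).
\end{equation}
The same argument at $t=0$ gives $\liminf\e^{-2}\int H(F_0^\e)\d x\ge\frac12\|g_0\|^2$.

We write $o(1)$ for a term that tends to zero in $L^1_{\rm loc}([0,\infty)\times\R^3)$, and $\Od$ for a term bounded by $C\delta^\e+o(1)$. Any limit of a term $\Od$ is a measure $\mathfrak r$ as in Definition \ref{def2}. By \eqref{el1},
\begin{equation}\label{d1}
|g^\e-g|^2+\frac1{\e^2}\int\vv^2F\one_{F\ge\omega}\d v\le C\delta^\e,\qquad\frac H{\e^2}\le C\delta^\e+C|g|^2.
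\end{equation}
The function $\min\{1,H^{1/2}\}$ is bounded and tends to zero in measure, while $g,E,B$ are fixed $L^2$ functions. Therefore
\begin{equation}\label{d2}
\min\{1,H^{1/2}\}\Big(\frac H{\e^2}+|E^\e|^2+|B^\e|^2\Big)=\Od.
\end{equation}

Call $(t,x)$ \emph{good} if $H\le\eta_0^2$, and \emph{bad} otherwise. At each time the bad set has measure $O(\e^2)$. At good points let $\phi,M,Y$ be given by Lemma \ref{lemrelax}. At bad points set $\phi=0$ and $Y=0$. Then
\[
z^\e=\frac{2Y}{\e^2\sqrt\mu}
\]
is bounded in $L^2_{t,x}(|\cdot|_-)$; let $z$ be its weak limit. At good points $g^\e=\frac2\e(e^{\phi/2}-1)+\e z^\e$. It follows that $\phi/\e\rightharpoonup g$, and so $g(t,x)\in\N$. Lemma \ref{lemrelax}, \eqref{d1} and \eqref{d2} give
\begin{equation}\label{d3}
\Big|\frac\phi\e-g\Big|^2+\frac{|\phi|^3}{\e^2}+\frac{1+H}{\e^2}\one_{\rm bad}+\frac{|E^\e|+|B^\e|}\e\big(|\phi|^2+\one_{\rm bad}\big)=\Od.
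\end{equation}
By \eqref{el2}, at all points
\begin{equation}\label{expand}
|\tF-\mu(1+\phi)|+\omega\zeta\le C\omega\big(|\phi|^2+\one_{\rm bad}\big)+C\sqrt\omega\,|Y|.
\end{equation}

\subsection{Macroscopic Estimate}

\begin{lemma}\label{lemflux}
Let $S$ be a pair of polynomials.

(1) If $\deg S\le2$, then in $L^\infty_tL^1_{\rm loc}$, and also at $t=0$,
\[
\frac1\e\int S(F-\mu)\d v-\langle S,g^\e\rangle\to0,\qquad\frac1\e\int\chi_RS(\tF-\mu)\d v-\langle S,g^\e\rangle\to0.
\]

(2) Let $S\perp\N$. Then $\e^{-2}\int\chi_RS\tF\d v$, and also $\e^{-2}\int SF\d v$ if $\deg S\le2$, are of the form
\[
\langle S,z^\e\rangle+\tfrac12\langle S,g^2\rangle+\big\langle S,g\,(\phi/\e-g)\big\rangle+\Od.
\]
In particular they converge to $\langle S,z+\frac12g^2\rangle+\mathfrak r$.
\end{lemma}

\begin{proof}
For $0\le M\le\omega$ we have the tail bound
\begin{equation}\label{tail}
\int_{|v|>R}\vv^2(\sqrt F-\sqrt M)^2\d v\le\int\vv^2F\one_{F\ge\omega}\d v+Ce^{-R^2/4}.
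\end{equation}
With $M=\mu$ it gives $\int\vv^2(\sqrt F-\sqrt\mu)^2\d v\le CR^2H+Ce^{-R^2/4}$. Part (1) follows from $F-\mu=\e\mu g^\e+(\sqrt F-\sqrt\mu)^2$ and \eqref{el2}.

In part (2), bad points contribute $\Od$ by \eqref{el1} and \eqref{d3}. At good points $F=M+2\sqrt MY+Y^2$, and $\tF=F+O(Y^2)$ by \eqref{el2}. Since $S\perp\N$,
\[
\int SM\d v=\tfrac12\langle S,\phi^2\rangle+O(|\phi|^3),\qquad\frac2{\e^2}\int S\sqrt M\,Y\d v=\langle S,z^\e\rangle+O(|\phi||z^\e|_-).
\]
Inserting $\chi_R$ changes these expressions by a negligible amount. The integral of $|S|Y^2$ over $|v|\le2R$ is at most $CR^{C}D=\e^2o(1)$. The remaining part of that integral occurs only for $F$, and is $\e^2\Od$ by \eqref{tail} and \eqref{d1}. We conclude with \eqref{d3}.
\end{proof}

\subsection{Dissipation Estimate}

The family $r/\e^2$ is bounded in $L^2(\mathrm dt\mathrm dx\mathrm d\lambda)$, and its restriction to the bad set tends weakly to zero. In \eqref{rexp} the quadratic terms are $O(\e^4)$ in $L^1_{\rm loc}$, and $M\to\mu$. Hence
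\begin{equation}\label{rlim}
\frac r{\e^2}\ \text{ and }\ \frac r{\e^2}\one_{\rm good}\ \text{ converge weakly to }\ \tfrac12\sqrt{\mu\mu_*}\jump z.
\end{equation}
In particular $z\in L^2_{t,x}(\mathcal W)$. By Helly's theorem we may assume that for every $t$,
\[
\frac1{\e^4}\int_0^t\!\!\int D\one_{\rm bad}\d x\d\tau\to\mathfrak b(t).
\]

The next lemma includes the entropy dissipated in the initial layer. Such layers were treated by Saint-Raymond \cite{SR09} for the Euler limit.

\begin{lemma}\label{lemdiss}
For every $t>0$,
\[
\liminf_{\e\to0}\frac1{\e^4}\int_0^t\!\!\int D\one_{\rm good}\d x\d\tau\ge\frac12\|\PP^\perp g_0\|^2+\int_0^t\!\!\int\D(z)\d x\d\tau.
\]
\end{lemma}

\begin{proof}
By \eqref{rlim}, the time interval $(\e,t)$ accounts for the last term. On $(0,\e)$ use the fast time $\tau=t/\e^2$, and let $g^{\rm in}$ be the weak-$*$ limit of $g^\e(\e^2\tau)$. In this variable $r/\e$ is bounded in $L^2$, and
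\[
\frac r\e=\sqrt{\mu\mu_*}\Big(\frac12\jump{g^\e}+\frac\e4\big(g^{\e\prime}g_*^{\e\prime}-g^\e g^\e_*\big)\Big).
\]
So $r/\e$ and $r\one_{\rm good}/\e$ converge weakly to $\frac12\sqrt{\mu\mu_*}\jump{g^{\rm in}}$.

Write \eqref{ren} in the variable $\tau$ and divide by $\e$. By \eqref{el2}, $\tF-\mu$ is $O(\e)$ in $L^2$, so the transport and force terms tend to zero. The measure term has mass $O(\e)$. Lemma \ref{lemlim} gives
\[
\partial_\tau\langle g^{\rm in},\varphi\rangle+\D(g^{\rm in},\varphi)=0,\qquad g^{\rm in}(0)=g_0.
\]
By Lemma \ref{lemdense} this holds for all $\varphi$ in the domain $\mathcal W\cap L^2(\mu)$ of the closed form $\D$. Thus $g^{\rm in}=e^{-\tau L}g_0$, where $L\ge0$ is the self-adjoint operator of that form. Its kernel is $\N$, so the spectral theorem gives $\int_0^\infty\!\int\D(g^{\rm in})\d x\d\tau=\frac12\|\PP^\perp g_0\|^2$. Weak lower semicontinuity completes the proof.
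\end{proof}

\section{Global Existence}\label{secexist}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Here $\e$ is fixed and $N\to\infty$.

\emph{Step 1. Approximation.} Restrict the data to $[-N,N]^3$ and regard them as periodic. Then perform four operations:
\begin{itemize}
\item mollify in $x$ at scale $1/N$;
\item replace $F_0/\mu$ on $\{|v|>N\}$ by its $\mu$-average there;
\item apply $T_{1/N}$ to $F_0/\mu$;
\item take the convex combination with $(\mu,0,0)$, giving the latter weight $1/N$.
\end{itemize}
None of these increases $\HH$, and the constraints are preserved on $|x|<N/2$. The new data are smooth, have Gaussian upper and lower bounds in $v$, and converge to the original data.

Let $\Lambda=1-\varsigma^6\Delta_x^3$. Replace the laws of Amp\`ere and Gauss by
\[
\Lambda(\partial_tE-\nabla_x\times B)=-j^\e,\qquad\Lambda\nabla_x\cdot E=n^\e,
\]
and replace $E_0$ by $\Lambda^{-1}E_0$. The conserved field energy now contains the additional term $\frac12\varsigma^6\|\nabla_x^3(E,B)\|^2$. We take $\varsigma=\varsigma_N\to0$ so small that this term is initially at most $1/N$, and that $\|\Lambda^{-1}E_0-E_0\|\le1/N$. Replace the kernel by $a_N\mathcal B_N$, where
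\[
\mathcal B_N=\min\{|w|^\gamma,N\}\,b\,\one_{1/N\le\vartheta\le\pi-1/N},\qquad a_N=\Big(1+\frac1N\int F\d v\Big)^{-1}.
\]

This problem is solved like the approximate problems of \cite{DL,DL2}. The collision term is globally Lipschitz on $L^1_v$ and has linear growth in each polynomially weighted $L^\infty_v$. For given $C^1$ fields, $F$ is therefore obtained by iteration along characteristics. The map from fields to fields is continuous and compact, because $\Lambda^{-1}$ gains six derivatives. Schauder's theorem gives a local solution, and the energy controls the fields in $H^3\subset C^1$, so the solution is global.

On bounded time intervals the solution $F_N$ decays faster than any power of $v$ and has a Gaussian lower bound. Hence the conservation laws, the entropy inequality, and \eqref{ren} with $\Xi=0$ all hold. The constraints persist on $|x|<N/2$, since their discrepancies do not depend on time. In particular $\iint a_ND_N\le\e^4(\HH(0)+o(1))$.

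\emph{Step 2. Compactness.} By \eqref{ren} and \eqref{Q1}, $(\partial_t+\e^{-1}v\cdot\nabla_x)\tF_N$ is bounded in $L^1_{\rm loc}(\mathrm dt\mathrm dx;H^{-3}_{v,\rm loc})$, while $\tF_N$ is bounded in $L^\infty$. Under these two bounds, velocity averages against $C_c^\infty$ functions are relatively compact in $L^1_{\rm loc}$; see \cite[Chapter 1]{BGP}.

For compactness in $v$ we follow an idea of \cite{AM}. Let $f=e^{-|v|^2}\sqrt{F_{N,i}}$ for one species $i$. Let $\bar b$ be the integral of $b$ over $\{\vartheta_1\le\vartheta\le\pi/2\}$, which tends to infinity as $\vartheta_1\to0$. Let $Q^+$ be the gain operator with kernel $b\one_{\vartheta_1\le\vartheta\le\pi/2}/\bar b$. Since $f'f_*'-ff_*=e^{-|v|^2-|v_*|^2}r$, the Cauchy--Schwarz inequality gives, for $N\ge1/\vartheta_1$,
\[
\Big\|f\int f\d v-Q^+(f,f)\Big\|_{L^2_v}^2\le CD_N/\bar b.
\]
By Bouchut--Desvillettes \cite{BD}, $\|Q^+(f,f)\|_{\dot H^1}\le C_{\vartheta_1}\|\vv f\|_{L^2}^2$ for a square integrable angular kernel. The $L^1$ norm of $f(\cdot+y)-f$ is at most $2\int f\d v$. So on every ball,
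\[
\|f(\cdot+y)-f\|^2_{L^1(|v|\le L)}\le C_L\big(C_{\vartheta_1}\varrho|y|+(D_N/\bar b)^{1/2}\big).
\]
Locally in $(t,x)$, the set $\{\varrho>K\}$ has measure $O(1/K)$, and $a_N\ge\frac12$ off this set for large $N$. Let $N\to\infty$, then $y\to0$, $\vartheta_1\to0$ and $K\to\infty$. We find that $\tF_N$ is equicontinuous in $L^1_{\rm loc}$ under translations in $v$.

Thus $\tF_N$ is compact in $L^1_{\rm loc}$ for every $\beta$. By the entropy bound, a subsequence satisfies $F_N\to F$ a.e.\ and in $L^1_{\rm loc}(\mathrm dt\mathrm dx;L^1(\vv^k\d v))$ for all $k<2$. The fields converge weakly.

\emph{Step 3. Properties (a) and (b).} Let $\mathfrak m$ be the weak-$*$ limit of the approximate total entropies, minus $\HH$. Fatou's lemma gives (a). The linear equations in (b) pass to the limit.

For the momentum, let $\chi$ be a test field. The work of the Lorentz force is
\[
\iint\Lambda(\nabla_x\cdot E)\,(\chi\cdot E)+\Lambda(\nabla_x\times B-\partial_tE)\cdot(B\times\chi)\d x\d t.
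\]
Integrate the part $-\varsigma^6\Delta_x^3$ of $\Lambda$ by parts three times. The terms in which $\chi$ is not differentiated give the usual momentum identity, for $(E,B)$ and for each pair $\varsigma^3\partial_{ijk}(E,B)$.

In the other terms, integrate the derivative $\nabla_x$ or $\partial_t$ by parts once more, using $\partial_tB=-\nabla_x\times E$. What remains is bounded by
\[
C\iint|\nabla_x\chi|\,\varsigma^6|\nabla_x^3(E,B)|^2\d x\d t+O(\varsigma).
\]
This gives \eqref{mom}, with
\[
\mathfrak m_0=\lim\Big\{(E_N-E)\times(B_N-B)+\varsigma^6\sum\partial_{ijk}E_N\times\partial_{ijk}B_N\Big\}.
\]
The measure $\mathfrak m_1$ is dominated by the defect of field energy and by the kinetic energy lost to $|v|=\infty$. By \eqref{el1}, the latter is dominated by the entropy defect. So $\mathfrak m_0$ and $\mathfrak m_1$ obey the required bounds.

\emph{Step 4. Property (c).} The left side of \eqref{ren} passes to the limit. Define the distribution $\Xi$ as its limit minus $\e^{-2}\Q[p\varphi]$, where $\varphi$ may now depend on $(t,x)$. Split the collision integrals at an angle $\vartheta_0$.

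In \eqref{nongraz}, $(a_N\mathcal B_N/\mathcal B)^{1/2}r_N$ converges to $r$ weakly in $L^2$. The factor $(a_N\mathcal B_N/\mathcal B)^{1/2}\sqrt{F_NF_{N*}}\,p_N\varphi$ converges strongly. So the term linear in $r_N$ converges. The quadratic terms are bounded by $\|\varphi\|_\infty\e^4(\HH(0)+o(1))$, and they are lower semicontinuous if $\varphi\ge0$.

The grazing parts are estimated by \eqref{Q1} and \eqref{Q2}. Letting $\vartheta_0\to0$ gives
\[
|\Xi(\varphi)|\le C_\beta\e^2\HH(0)\|\varphi\|_\infty,\qquad\Xi(\varphi)\ge0\ \text{ for }\varphi\ge0.\qedhere
\]
\end{proof}

\section{Limit to the Two-fluid Incompressible NSFM System}\label{seclimit}

\subsection{The Limit Equations}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
We keep the notation of Section \ref{secapriori}.

\emph{Step 1. Constraints and energy.} The continuity equations give $\nabla_x\cdot\langle v,g\rangle=0$. Multiplying \eqref{mom} by $\e$ gives $\nabla_x\langle|v|^2,g\rangle=0$, so this $L^2$ function vanishes. Hence
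\[
g=\tfrac12nq_1+u\cdot v+\theta\psi,\qquad\nabla_x\cdot u=0,\qquad|g|^2=\tfrac12n^2+2|u|^2+5\theta^2,
\]
and Gauss's law becomes $\nabla_x\cdot E=n$. Define
\[
\Pi=\langle A,z\rangle,\qquad\mathsf h=\langle v\psi,z\rangle,\qquad J=\langle q_1v,z\rangle.
\]
The form $\D$ is invariant under $O(3)$ and under exchange of the species. So $\widehat A$, $\widehat{v\psi}$ and $\widehat{q_1v}$ are mutually $\D$-orthogonal. For traceless symmetric $\mathsf S$ and $\xi\in\R^3$,
\[
\D(\widehat A:\mathsf S)=4\nu|\mathsf S|^2,\qquad\D(\widehat{v\psi}\cdot\xi)=5\kappa|\xi|^2,\qquad\D(\widehat{q_1v}\cdot\xi)=\sigma_e|\xi|^2.
\]
By \eqref{hat} and Bessel's inequality, $\D(z)\ge|\Sigma|^2$. Now \eqref{entropy}, \eqref{Hlim} and Lemma \ref{lemdiss} give \eqref{energy}, with $\mathfrak d_0$ as in \eqref{data}.

\emph{Step 2. Momentum and current.} Gaussian integration gives
\[
\tfrac12\langle A,g^2\rangle=2u\otimes u-\tfrac23|u|^2\mathbb I,\qquad\tfrac12\langle v\psi,g^2\rangle=5\theta u,\qquad\tfrac12\langle q_1v,g^2\rangle=nu.
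\]
Lemma \ref{lemflux} with $S=q_1v$ shows that $j^\e\to nu+J+\mathfrak r$. Maxwell's equations then pass to the limit.

Test \eqref{mom} against solenoidal fields and apply Lemma \ref{lemflux} with $S=A$. The defect of $\mathbb T$ and the limit of $\mathfrak m_1^\e$ are of type $\mathfrak r$. The defect of the momentum is
\[
\mathfrak p=\lim\big\{(E^\e-E)\times(B^\e-B)+\mathfrak m_0^\e\big\},
\]
so $\|\mathfrak p(t)\|_{\mathcal M}\le\mathfrak d(t)$. In the same way $\|\mathfrak p_0\|_{\mathcal M}\le\HH_0-\frac12\|(g_0,E_0,B_0)\|^2\le\mathfrak d_0$. This proves the first and third lines of \eqref{diss}.

\emph{Step 3. The heat equation.} Take $\varphi=\psi_R$ in \eqref{ren} and divide by $\e$. By Lemma \ref{lemflux}, the first two terms converge to
\[
5\partial_t\theta+\nabla_x\cdot(5\theta u+\mathsf h+\mathfrak r),
\]
with the initial value given in \eqref{data}. The magnetic term vanishes because $\psi_R$ is radial. The measure term has mass $O(\e R^2)$.

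Since $q_1v\perp\N$, we have $\int q_1\mu(1+\phi)\nabla\psi_R\d v=O(e^{-R^2/4})$. By \eqref{expand} and \eqref{d3}, the electric term is therefore bounded by
\[
C\e^{-1}|E^\e|\big(|\phi|^2+\one_{\rm bad}+D^{1/2}+e^{-R^2/4}\big)=\Od.
\]

It remains to treat $\e^{-3}\Q[p\psi_R]$. At good points, \eqref{el1}, \eqref{el2} and Lemma \ref{lemrelax} give, for every $L\ge1$,
\[
\varrho_\sharp\le\int\big(L^5\vv^{\gamma_0}+L^{\ell-2}\vv^2\big)F\one_{F\ge\omega}\d v\le CL^5D+CL^{\ell-2}H.
\]
With $L=\e^{-1/5}$, the integral of $\varrho_\sharp\one_{\rm good}$ over a compact set is $O(\e^{2+(2-\ell)/5})$. By \eqref{Q4}, the contribution of the good points is, in $L^1_{\rm loc}$,
\[
O\big(\e R^2+e^R\e^{(2-\ell)/10}+\e^{-1}e^{-R^2/16}\big)\to0.
\]
At bad points \eqref{Q3} gives
\[
\frac{|\Q[p\psi_R]|}{\e^3}\one_{\rm bad}\le o(1)+C\Big(\frac{D}{\e^4}\one_{\rm bad}\Big)^{1/2}\Big(\frac{1+H}{\e^2}\one_{\rm bad}\Big)^{1/2}.
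\]
By \eqref{d3} and the Cauchy--Schwarz inequality, the limit $\mathfrak s$ of this part satisfies \eqref{sbound}.

\emph{Step 4. The laws of Newton, Fourier and Ohm.} Fix $\varphi\in C_c^\infty$ and let $\e\to0$ in \eqref{ren}. The time derivative and the measure term vanish. The transport term tends to $\langle v\cdot\nabla_xg,\varphi\rangle$, and the electric term to $-\langle q_1E\cdot v,\varphi\rangle$. By \eqref{rlim} and Lemma \ref{lemlim}, the collision term tends to $-\D(z,\varphi)$.

In the magnetic term insert \eqref{expand}. The part $\mu$ integrates to zero, and the part containing $Y$ is $o(1)$. By \eqref{d3}, $B^\e\otimes\phi/\e$ differs from $B\otimes g$ by a weakly vanishing term and a term $\Od$. So the magnetic term tends to $-\langle q_1(u\times B)\cdot v,\varphi\rangle$ plus a defect. Altogether,
\begin{equation}\label{closure}
\begin{gathered}
\langle v\cdot\nabla_xg-q_1(E+u\times B)\cdot v,\varphi\rangle+\D(z,\varphi)=\mathfrak r_\varphi,\\
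\|\mathfrak r_\varphi(t)\|_{\mathcal M}\le C\mathfrak d(t)\int\omega|v\times\nabla\varphi|\d v,
\end{gathered}
\end{equation}
with $C$ independent of $\varphi$.

By Lemma \ref{lemdense} we may let $\varphi$ tend to $\widehat A$, $\widehat{v\psi}$ and $\widehat{q_1v}$, keeping the defect of type $\mathfrak r$. The first entry of the bracket in \eqref{closure} equals
\[
A:\nabla_xu+v\psi\cdot\nabla_x\theta-q_1v\cdot\big(E+u\times B-\tfrac12\nabla_xn\big).
\]
By \eqref{hat} and Step 1, we obtain the last two lines of \eqref{diss}.
\end{proof}

\subsection{Weak--Strong Stability}

\begin{proposition}\label{propws}
Let $U$ be a dissipative solution. Let $\bar U\in C([0,t_1];H^4_x)$ solve \eqref{NSFM}, with fluxes $\bar\Sigma$ and $\|\bar u\|_{L^\infty_{t,x}}<1$. Then for a.e.\ $t\le t_1$,
\[
\|U(t)-\bar U(t)\|^2+\mathfrak d(t)+\mathfrak b(t)+\int_0^t\|\Sigma-\bar\Sigma\|^2\d\tau\le C\big(\|U_0-\bar U(0)\|^2+\mathfrak d_0\big).
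\]
\end{proposition}

\begin{proof}
By the equations, $\bar U\in C^1_tH^2_x$, so $\bar U$ and $\bar\Sigma$ are admissible test functions by density. Put $\check U=U-\bar U$, $\check\Sigma=\Sigma-\bar\Sigma$ and $\check\jmath=j-\bar j$. For a polynomial expression $X$, let $\mathsf L[X]$ be its linearization at the barred solution, evaluated on these differences. We write $\simeq$ for equality up to terms bounded by $C(\|\check U\|^2+\mathfrak d)$.

Both field pairs solve Maxwell's equations and one of them is regular. Hence the polarized momentum identity holds:
\[
\partial_t\mathsf L[E\times B]-\nabla_x\cdot\mathsf L[\mathbb T]=-\mathsf L[nE+j\times B].
\]
Subtract the two momentum equations, use this identity, and test against $\bar u$. With the equation for $\bar u$ and $\nabla_x\cdot\check u=0$, we get
\[
\frac{\mathrm d}{\mathrm dt}\int\bar u\cdot(2\check u+\check E\times\check B+\mathfrak p)\simeq\int\big(\check\Pi:\nabla_x\bar u-\check u\cdot(\nabla_x\cdot\bar\Pi)\big)+\int\mathsf L[u\cdot(nE+j\times B)].
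\]
By the two versions of Newton's law, the first integral on the right is $\simeq-\frac2{4\nu}\int\bar\Pi:\check\Pi$. In the same way,
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int5\bar\theta\check\theta&\simeq-\frac2{5\kappa}\int\bar{\mathsf h}\cdot\check{\mathsf h}+\int\bar\theta\,\mathfrak s,\\
\frac{\mathrm d}{\mathrm dt}\int\big(\bar E\cdot\check E+\bar B\cdot\check B+\tfrac12\bar n\check n\big)&=\int\mathsf L\big[-E\cdot j+\tfrac12j\cdot\nabla_xn\big].
\end{align*}

For $j=nu+J$ one has the algebraic identity
\[
u\cdot(nE+j\times B)-E\cdot j+\tfrac12j\cdot\nabla_xn=-J\cdot\big(E+u\times B-\tfrac12\nabla_xn\big)+\tfrac14u\cdot\nabla_x(n^2).
\]
The linearization of the last term has integral zero. Also, $\check\jmath$ differs from $\mathsf L[nu+J]$ only by $\check n\check u+\mathfrak r$. By Ohm's law, the two $\mathsf L$-terms thus add up to $\simeq-\frac2{\sigma_e}\int\bar J\cdot\check J$. Consequently
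\[
\frac{\mathrm d}{\mathrm dt}\Big\{(\bar U,\check U)+\int\bar u\cdot(\check E\times\check B+\mathfrak p)\Big\}\simeq-2(\bar\Sigma,\check\Sigma)+\int\bar\theta\,\mathfrak s.
\]

The same algebraic identity shows that $\bar U$ satisfies \eqref{energy} with equality and without defects. Subtract that equality, and the time integral of the last relation, from \eqref{energy}. By \eqref{sbound}, the term containing $\mathfrak s$ is at most $\frac12\mathfrak b(t)+C\int_0^t\mathfrak d$. We obtain
\begin{multline*}
\tfrac12\|\check U\|^2+\mathfrak d-\int\bar u\cdot(\check E\times\check B+\mathfrak p)+\tfrac12\mathfrak b+\int_0^t\|\check\Sigma\|^2\d\tau\\
\le\|\check U(0)\|^2+2\mathfrak d_0+C\int_0^t\big(\|\check U\|^2+\mathfrak d\big)\d\tau.
\end{multline*}
The first three terms on the left are at least $(1-\|\bar u\|_{L^\infty})(\frac12\|\check U\|^2+\mathfrak d)$. Gr\"onwall's lemma concludes the proof.
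\end{proof}

\subsection{Strong Convergence}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
It suffices to argue along a subsequence given by Theorem \ref{thm2}. By \eqref{prep}, $\mathfrak d_0=0$. Proposition \ref{propws} gives $U=\bar U$, $\Sigma=\bar\Sigma$ and $\mathfrak d=0$ on $(0,T)$, and so $j=\bar j$. It follows that
\[
d^\e(t):=\int\delta^\e\d x+\mathfrak m^\e(t)\to0\qquad\text{in }L^1_{\rm loc}([0,T)).
\]
We must upgrade this to uniform convergence in time.

Consider the quantities
\[
\frac1\e\int vF\d v+E^\e\times B^\e+\mathfrak m_0^\e,\qquad\frac1\e\int\psi_R(\tF-\mu)\d v,\qquad E^\e,\qquad B^\e,
\]
each tested against a fixed test function of $x$, which is solenoidal for the first. By Lemma \ref{lemflux} and Step 3 above, the time derivative of each is the sum of a term bounded in $L^2_t$ and a measure whose mass tends to zero. So they converge uniformly on $[0,t_1]$, off null sets of times. By Gauss's law the same holds for $n^\e$.

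Take any times $t_\e\to t\in[t_0,t_1]$ outside the exceptional null sets. Use Lemma \ref{lemflux}(1), and approximate $\bar U(t)$ by test functions. At time $t_\e$ we find
\begin{multline*}
\int\Big\{\langle g,g^\e-g\rangle+\bar E\cdot(E^\e-\bar E)+\bar B\cdot(B^\e-\bar B)\Big\}\d x\\
+\int\bar u\cdot\big((E^\e-\bar E)\times(B^\e-\bar B)+\mathfrak m^\e_0\big)\to0.
\end{multline*}
On the other hand, \eqref{entropy}, Lemma \ref{lemdiss} and the energy identity for $\bar U$ give
\[
\limsup_{\e\to0}\,(\HH^\e+\mathfrak m^\e)(t_\e)\le\tfrac12\|U_0\|^2-\int_0^t\|\bar\Sigma\|^2\d\tau=\tfrac12\|\bar U(t)\|^2.
\]
When $\PP^\perp g_0=0$, this bound holds for $t=0$ as well.

Expanding the squares in $\delta^\e$ and combining the last two displays, we obtain
\[
d^\e(t_\e)\le\int\bar u\cdot\big((E^\e-\bar E)\times(B^\e-\bar B)+\mathfrak m^\e_0\big)+o(1)\le\|\bar u(t_\e)\|_{L^\infty_x}\,d^\e(t_\e)+o(1).
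\]
Hence $d^\e(t_\e)\to0$. In view of \eqref{d1}, this proves the theorem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, Entropy dissipation and long-range interactions, Arch. Ration. Mech. Anal. 152 (2000).
\bibitem{AV} R. Alexandre, C. Villani, On the Boltzmann equation for long-range interactions, Comm. Pure Appl. Math. 55 (2002).
\bibitem{A} D. Ars\'enio, From Boltzmann's equation to the incompressible Navier--Stokes--Fourier system with long-range interactions, Arch. Ration. Mech. Anal. 206 (2012).
\bibitem{AM} D. Ars\'enio, N. Masmoudi, Regularity of renormalized solutions in the Boltzmann equation with long-range interactions, Comm. Pure Appl. Math. 65 (2012).
\bibitem{AS13} D. Ars\'enio, L. Saint-Raymond, Solutions of the Vlasov--Maxwell--Boltzmann system with long-range interactions, C. R. Math. Acad. Sci. Paris 351 (2013).
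\bibitem{AS} D. Ars\'enio, L. Saint-Raymond, \emph{From the Vlasov--Maxwell--Boltzmann System to Incompressible Viscous Electro-magneto-hydrodynamics}, EMS, 2019; arXiv:1604.01547.
\bibitem{BGL} C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic equations II, Comm. Pure Appl. Math. 46 (1993).
\bibitem{BD} F. Bouchut, L. Desvillettes, A proof of the smoothing properties of the positive part of Boltzmann's kernel, Rev. Mat. Iberoamericana 14 (1998).
\bibitem{BGP} F. Bouchut, F. Golse, M. Pulvirenti, \emph{Kinetic Equations and Asymptotic Theory}, Gauthier-Villars, 2000.
\bibitem{BDS} Y. Brenier, C. De Lellis, L. Sz\'ekelyhidi, Weak-strong uniqueness for measure-valued solutions, Comm. Math. Phys. 305 (2011).
\bibitem{DL} R. J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, Ann. of Math. 130 (1989).
\bibitem{DL2} R. J. DiPerna, P.-L. Lions, Global weak solutions of Vlasov--Maxwell systems, Comm. Pure Appl. Math. 42 (1989).
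\bibitem{FGSW} E. Feireisl, P. Gwiazda, A. \'Swierczewska-Gwiazda, E. Wiedemann, Dissipative measure-valued solutions to the compressible Navier--Stokes system, Calc. Var. Partial Differential Equations 55 (2016).
\bibitem{GSR} F. Golse, L. Saint-Raymond, The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels, Invent. Math. 155 (2004).
\bibitem{Guo} Y. Guo, Classical solutions to the Boltzmann equation for molecules with an angular cutoff, Arch. Ration. Mech. Anal. 169 (2003).
\bibitem{GuoVMB} Y. Guo, The Vlasov--Maxwell--Boltzmann system near Maxwellians, Invent. Math. 153 (2003).
\bibitem{HIS} H. Houamed, S. Ibrahim, B. Said-Houari, Optimal time-decay of global solutions to the Navier--Stokes--Maxwell system, arXiv:2609.15095.
\bibitem{JLei} N. Jiang, Y. Lei, The incompressible Navier--Stokes--Fourier--Maxwell system limits of the Vlasov--Maxwell--Boltzmann system for soft potentials: the noncutoff cases and cutoff cases, arXiv:2308.12607.
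\bibitem{JL18} N. Jiang, Y.-L. Luo, Global classical solutions to the two-fluid incompressible Navier--Stokes--Maxwell system with Ohm's law, Commun. Math. Sci. 16 (2018).
\bibitem{JL} N. Jiang, Y.-L. Luo, From Vlasov--Maxwell--Boltzmann system to two-fluid incompressible Navier--Stokes--Fourier--Maxwell system with Ohm's law: convergence for classical solutions, Ann. PDE 8 (2022).
\bibitem{LM} C. D. Levermore, N. Masmoudi, From the Boltzmann equation to an incompressible Navier--Stokes--Fourier system, Arch. Ration. Mech. Anal. 196 (2010).
\bibitem{LiM} P.-L. Lions, N. Masmoudi, From the Boltzmann equations to the equations of incompressible fluid mechanics I, II, Arch. Ration. Mech. Anal. 158 (2001).
\bibitem{LXZ} S. Liu, Y. Xu, F. Zhou, Global dynamics and the diffusive limit of the one-species non-cutoff Vlasov--Maxwell--Boltzmann system, arXiv:2611.19239.
\bibitem{SR} L. Saint-Raymond, Convergence of solutions to the Boltzmann equation in the incompressible Euler limit, Arch. Ration. Mech. Anal. 166 (2003).
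\bibitem{SR09} L. Saint-Raymond, Hydrodynamic limits: some improvements of the relative entropy method, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{XZGW} Y. Xu, F. Zhou, W. Gong, W. Wu, Diffusive limit of the Vlasov--Maxwell--Boltzmann system without angular cutoff, arXiv preprint, 2024.
\bibitem{YZ} T. Yang, M. Zhong, Diffusion limit with optimal convergence rate of classical solutions to the Vlasov--Maxwell--Boltzmann system, arXiv:2404.18389.
\end{thebibliography}
\end{document}
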